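\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\BC}{BC}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
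\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\bs}{\backslash}

\title[Galois periods on unitary groups]{Galois periods on unitary groups and poles of Asai $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F67, 11F70; Secondary 11G18, 22E55}

\begin{document}

\begin{abstract}
Let $E/F$ and $K/F$ be distinct quadratic extensions of number fields, such that every archimedean place splits in one of them. By comparing two relative trace formulas, we prove that the periods for $\U(V)\subseteq\U(V_K)$ detect the pole of the Asai $L$-function. The result holds in every rank and for every cuspidal base change, with no local condition on the representation. It follows that Hirzebruch--Zagier cycles on compact unitary Shimura varieties detect these poles.
\end{abstract}

\maketitle
\tableofcontents

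\section{Introduction}

Let $E/F$ and $K/F$ be quadratic extensions of number fields, and let $V$ be a Hermitian space over $E$. The twisted Gan--Gross--Prasad conjecture \cite{GGP} concerns the embedding $\U(V)\subseteq \U(V_K)$. It predicts that the integral over $\U(V)$ of a cusp form on the larger group, taken against a theta series, is governed by the central value of an Asai $L$-function. Under local hypotheses, this was proved by Wang \cite{Wang} for $K=E$ and by Lu--Wang--Zhang \cite{LWZ} for $K\ne E$. See Le \cite{Le} for the local conjecture.

The same embedding carries a more basic period, the integral with no theta series, which we call the \emph{Galois period}. It should be governed by the pole of the Asai $L$-function at $s=1$. If $E$ is replaced by $F\times F$, this is a theorem of Flicker \cite{Fl88}. If $K=E$, it is Jacquet's characterization of quadratic base change by unitary periods \cite{Ja05,Ja10}.

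The remaining case $K\neq E$ is the one in which both groups can have Shimura varieties. The Galois period is then an integral over a middle-dimensional algebraic cycle, which generalizes the Hirzebruch--Zagier curves \cite{HZ}, and its relation with the pole is predicted by Tate's conjecture. For Hilbert modular surfaces the relation is due to Harder--Langlands--Rapoport \cite{HLR}. In higher rank, Getz and Wambach \cite{GW} deduced the nonvanishing of a period from the pole for CM extensions, under local hypotheses that include supercuspidality at a split place. The local counterpart is the subject of a conjecture of Prasad \cite{Pr}.

We prove both directions of the criterion for $K\neq E$, in every rank and with no local hypothesis on the representation.

\subsection{Main result}
From now on $K\ne E$ and $n\ge2$. Put $L=EK$, and let $M$ be the third quadratic subfield of $L/F$. Let $\eta$ be the quadratic character of $E/F$. We assume throughout that
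\begin{equation}\label{eq:H}
\text{every archimedean place of $F$ splits in $E$ or in $K$.}
\end{equation}
This holds, for example, if $K$ is totally real or if $F$ is totally imaginary.

All global $L$-functions are partial. A unitary cuspidal automorphic representation $\Pi$ of $\GL_n(\A_L)$ is \emph{Hermitian} if $L(s,\Pi,\As_{L/K}\otimes\eta_{L/K}^{n-1})$ has a pole at $s=1$. These are the cuspidal representations that arise by standard base change from unitary groups for $L/K$. For an $n$-dimensional Hermitian space $V$ over $E$ and a cusp form $\varphi$ on $\U(V)(\A_K)$, put
\[
\cP_V(\varphi)=\int_{\U(V)(F)\bs\U(V)(\A_F)}\varphi(h)\,dh .
\]

\begin{theorem}\label{thm:main}
Let $\Pi$ be a Hermitian cuspidal representation of $\GL_n(\A_L)$. The following are equivalent.
\begin{enumerate}[\normalfont(1)]
\item There are a Hermitian space $V$ over $E$ and a cuspidal representation $\pi$ of $\U(V)(\A_K)$ with base change $\Pi$, such that $\cP_V$ is nonzero on $\pi$.
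\item $L(s,\Pi,\As_{L/E})$ has a pole at $s=1$.
\item $\Pi$ is the base change of a cuspidal representation $\Pi_M$ of $\GL_n(\A_M)$ such that $L(s,\Pi_M,\As_{M/F}\otimes\eta^{n-1})$ has a pole at $s=1$.
\end{enumerate}
\end{theorem}

Condition (3) says that, up to a character twist, $\Pi$ comes from a unitary group for $M/F$. This is the global form of Prasad's prediction.

\subsection{Prescribed signatures and algebraic cycles}
We can also control $V$. Let $v$ be a real place of $F$ that ramifies in $E$. We say that $\Pi$ is of \emph{discrete type} at $v$ if its components above $v$ are base changes of discrete series.

\begin{theorem}\label{thm:signature}
Suppose that the conditions of Theorem \ref{thm:main} hold. Let $R$ be a set of real places at which $\Pi$ is of discrete type, and fix a signature $(p_v,q_v)$ with $p_v+q_v=n$ for each $v\in R$. Then the space $V$ in {\normalfont(1)} can be chosen with these signatures, and with $\U(V)$ quasi-split at every other place that splits in $K$.
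\end{theorem}

Now suppose that $F$ and $K$ are totally real and that $E$ is CM. Fix signatures $(p_v,q_v)$ at all real places of $F$, at least one of them definite, and put $m=\sum_vp_vq_v$. If $V$ has these signatures, then at any neat level the groups $\U(V)\subseteq\U(V_K)$ give a finite morphism $\Sh_V\to\Sh_{V_K}$ of smooth projective complex varieties, of dimensions $m$ and $2m$. Matsushima's formula decomposes $H^{2m}(\Sh_{V_K},\C)$ according to automorphic representations. The \emph{$\Pi$-part} is the contribution of those with base change $\Pi$.

\begin{corollary}\label{cor:cycles}
Let $\Pi$ be Hermitian and cuspidal, of discrete type at every real place, and with the infinitesimal character of the trivial representation. Then $L(s,\Pi,\As_{L/E})$ has a pole at $s=1$ if and only if, for some $V$ with the given signatures and some level, a class in the $\Pi$-part of $H^{2m}(\Sh_{V_K},\C)$ has nonzero integral over $\Sh_V$. One can take $\U(V_K)$ quasi-split at all finite places.
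\end{corollary}

When the signature is $(n-1,1)$ at one place and definite at the others, the $\Pi$-part is expected to realize the Asai motive. The corollary then supplies the algebraic cycle that Tate's conjecture predicts from the pole.

\begin{remark}
We do not treat real places that ramify in both $E$ and $K$, or representations whose base change is not cuspidal. We prove no upper bound for the space of Tate classes. We use the base change theorems of Mok \cite{Mok} and Kaletha--M\'inguez--Shin--White \cite{KMSW}, in the form recalled in Section \ref{sec:notation}, and our results depend on their work.
\end{remark}

\subsection{Outline of proof}
Write $H=\U(V)$ and $G=\Res_{K/F}\U(V_K)$. The unitary trace formula of \cite{Wang,LWZ} integrates the automorphic kernel of $G$ over two copies of $H$, with one theta series on each copy. Its geometric terms depend on a choice of representatives for $H\bs G/H$, and this is the main difficulty in those papers.

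We put both theta series on the \emph{same} copy. Their product is a sum $\sum_{z\in V}\Phi(h^{-1}z)$, and the other copy carries the Galois period. The geometric side is now a sum over the $H$-orbits on $G/H\times V$. No representatives are needed. The generic stabilizer is trivial, so there is no endoscopy either.

The invariants of a point of $G/H$ lie in $M$. Accordingly, we compare with a trace formula on $\GL_n$ over $M$, rather than over $L$ as in \cite{GW,LWZ}. Cayley transforms identify both geometries with that of the Jacquet--Rallis Lie algebra \cite{JR}, so the fundamental lemma and smooth transfer follow from known theorems. We isolate $\Pi$ with the multipliers of Beuzart-Plessis--Liu--Zhang--Zhu \cite{BPLZZ}.

The periods against $\sum_z\Phi(h^{-1}z)$ are not Eulerian. To evaluate them, we let $\Phi$ spread out at one split place. The unitary side tends to a product of two Galois periods. The general linear side tends to Flicker's period times the value at $s=1$ of a second Asai $L$-function, and that value is nonzero.

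For $K=F\times F$, our orbital integrals are those of Liu's Fourier--Jacobi trace formula \cite{Liu}. For $K=E$, closely related ones appear in work of Leslie \cite{Les}. Recovering ordinary orbital integrals as limits of Jacquet--Rallis integrals is an idea of Xiao \cite{Xiao}, and our limit is a global and spectral version of it.

\subsection{Notation and measures}\label{sec:notation}
Put $\A=\A_F$ and $[G]=G(F)\bs G(\A)$. Let $\sigma$ and $c$ generate $\Gal(L/E)$ and $\Gal(L/K)$. Then $\sigma c$ generates $\Gal(L/M)$, and both $\sigma$ and $c$ restrict to the conjugation $a\mapsto\bar a$ of $M/F$. Fix $j\in M^\times$ with $\bar j=-j$. We write $\eta(h)$ for $\eta(\det h)$. Hermitian forms are linear in the first variable, and $z^*=\langle\cdot,z\rangle$. We write $F^n$ for columns and $F_n$ for rows.

Fix a nontrivial character $\psi$ of $\A/F$. Vector spaces carry self-dual measures. A place of $F$ is \emph{totally split} if it splits completely in $L$. A finite place $v$ is \emph{good} if it is unramified in $L$, the character $\psi_v$ has conductor $\cO_v$, the element $2j$ is a unit, and the residue field has more than $n+1$ elements.

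Fix Haar measures on $\GL_n(F_v)$ and on the unitary group of each isometry class of local Hermitian spaces. We require that they agree when $v$ splits in $E$, and that hyperspecial subgroups have volume $1$ when $v$ is good. Adelic groups carry the product measures. The letter $\cS$ denotes Schwartz functions.

We use two results on base change.
\begin{enumerate}[(a)]
\item Every cuspidal representation $\pi$ of a unitary group for $L/K$ has an isobaric base change $\BC(\pi)$, compatible with $\pi$ at almost all places. If $\Pi=\BC(\pi)$ is cuspidal, then it is Hermitian, and each local component of $\pi$ lies in the finite packet attached to $\Pi$ \cite{Mok,KMSW}. In particular, $\Pi$ determines the infinitesimal character of $\pi$ and its components at the places that split in $L/K$.
\item Two isobaric representations of $\GL_n(\A_L)$ that agree at almost all places of degree one over $F$ are isomorphic \cite[Theorem A]{Ram}.
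\end{enumerate}

\section{Relative trace formula on the general linear group}

\subsection{Orbital integrals on the general linear group}
Let
\[
G'=\Res_{M/F}\GL_n,\qquad H'=\GL_n,\qquad X'=\{s\in G':s\bar s=1\},\qquad W=F^n\times F_n .
\]
By Hilbert's Theorem 90, the map $g\mapsto s(g)=g\bar g^{-1}$ identifies $G'/H'$ with $X'$ on points over $F$, $F_v$ and $\A$. The group $H'$ acts on $X'\times W$ by
\[
h(s,x,y)=(hsh^{-1},hx,yh^{-1}).
\]
We call $(s,x,y)$ \emph{regular} if $\det(ys^{i+k}x)_{0\le i,k<n}$ is invertible. Regular points have closed orbits and trivial stabilizers, by Lemma \ref{lem:cayley} and Theorem \ref{thm:JR} below.

Let $\cS(X'_v)$ be the space of functions
\[
g\longmapsto\int_{H'(F_v)}f(gh)\eta(h)^{n-1}\,dh,\qquad f\in\cS(G'(F_v)).
\]
They are the Schwartz sections of a line bundle on $X'(F_v)$. Define $\cS(X'_v\times W_v)$ in the same way, and call its elements \emph{test functions}. The group $G'(F_v)$ acts on them by left translation in the first variable. At a good place, the \emph{unramified} test function is $f^\circ\otimes 1_{W(\cO_v)}$, where $f^\circ$ equals $1$ on $G'(\cO_v)$ and vanishes outside $G'(\cO_v)H'(F_v)$.

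\begin{definition}
Let $(s,w)=(s(g),x,y)$ be regular over $F_v$. Put
\begin{gather*}
\omega(g,w)=\eta\bigl(j^{-n(n-1)/2}\det(g)^{1-n}\det(x,sx,\dots,s^{n-1}x)\bigr),\\
\Orb(s,w;\Psi')=\omega(g,w)\int_{H'(F_v)}\Psi'(h^{-1}g,h^{-1}w)\,\eta(h)^n\,dh .
\end{gather*}
\end{definition}

Conjugation multiplies $\det(x,sx,\dots,s^{n-1}x)$ by $(-1)^{n(n-1)/2}\det(s)^{1-n}$. Hence the argument of $\eta$ lies in $F_v^\times$. We have
\[
\omega(h_1gh_2,h_1w)=\eta(h_1)^n\eta(h_2)^{n-1}\omega(g,w),
\]
so $\Orb(s,w;\Psi')$ depends only on the orbit of $(s,w)$. At a rational point, the product of the local factors $\omega$ is $1$.

\subsection{Global distribution on the general linear group}
A global test function $\Psi'$ is the product of a test function over $F_\infty$ and of local test functions at the finite places, almost all unramified. It is \emph{regular} if its component at some totally split finite place $v_1$ is supported on regular points. Put
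\[
\Sigma f(g)=\sum_{\gamma\in G'(F)/H'(F)}f(g^{-1}\gamma),\qquad f\in\cS(X'(\A)).
\]
The map $\Sigma$ is $G'(\A)$-equivariant. Its values have moderate growth and are invariant under the center $\A^\times$ of $H'(\A)$. Write $\Sigma\Psi'(g;w)$ for the result of applying $\Sigma$ in the first variable, and define
\begin{equation}\label{eq:I}
I(\Psi')=\int_{[H']}\sum_{w\in W(F)}\Sigma\Psi'(h;h^{-1}w)\,\eta(h)^n\,dh .
\end{equation}

\begin{proposition}\label{prop:geoGL}
If $\Psi'$ is regular, then \eqref{eq:I} converges absolutely and is continuous in $\Psi'_\infty$. Moreover,
\[
I(\Psi')=\sum_\xi\Orb(\xi;\Psi'_\infty)\prod_{v<\infty}\Orb(\xi;\Psi'_v),
\]
where $\xi$ runs over the regular $H'(F)$-orbits in $(X'\times W)(F)$.
\end{proposition}

\begin{proof}
Take $h$ in a Siegel set, with diagonal part $\diag(a_1,\dots,a_n)$ where $a_1\gg\dots\gg a_n>0$. Put $|h|=\max(a_1,a_n^{-1})$, and let $\|\cdot\|$ be an adelic height on $X'\times W$.

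Only regular points $\xi=(s,x,y)$ contribute. For such a point, one of the vectors $s^ix$ has nonzero last coordinate, and one of the $ys^i$ has nonzero first coordinate. The product formula then gives $|h|\ll\|h^{-1}\xi\|^C$ for a fixed $C$. The number of rational $\xi$ with $\|h^{-1}\xi\|\le t$ is bounded by a fixed power of $t|h|$, and $\Psi'$ decays faster than any power of the height. So the sum of the absolute values of the terms is $O(|h|^{-A})$ for every $A$, and the implied constant is a continuous seminorm of $\Psi'_\infty$. The expansion follows by unfolding, since stabilizers are trivial.
\end{proof}

\section{Relative trace formula on the unitary group}

\subsection{Orbital integrals on the unitary group}
Let $V$ be a Hermitian space of dimension $n$ over $E$, and put
\[
H=\U(V),\qquad G=\Res_{K/F}\U(V_K),\qquad X_V=\{s\in G:s\,\sigma(s)=1\}.
\]
Here $G(F)\subseteq\GL(V\otimes_EL)$, and $\sigma$ acts through $L$, with fixed group $H$. The group $G$ acts on $X_V$ by $g\cdot s=gs\sigma(g)^{-1}$.

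For $s\in X_V(F)$, the vectors fixed by $s\sigma$ form a Hermitian space over $E$, and its isometry class determines the $G(F)$-orbit of $s$. The same holds locally. The Hasse principle for Hermitian spaces therefore gives
\begin{equation}\label{eq:hasse}
X_V(F)\cap G(\A)\cdot1=G(F)\cdot1 .
\end{equation}

The group $H$ acts on $X_V\times V$ by $h(s,z)=(hsh^{-1},hz)$. We call $(s,z)$ \emph{regular} if $\det(z^*s^{i+k}z)_{0\le i,k<n}$ is invertible. For a Hermitian space $V$ over $E_v$, a test function $\Psi\in\cS(X_V\times V)$, and a regular point, put
\[
\Orb(s,z;\Psi)=\int_{H(F_v)}\Psi(h^{-1}sh,h^{-1}z)\,dh .
\]
At a good place, the \emph{unramified} family of test functions is the characteristic function of the integral points when $V$ has a self-dual lattice, and $0$ for the other $V$. By Lang's theorem, $X_V(\cO_v)=G(\cO_v)\cdot1$.

\subsection{Global distribution on the unitary group}
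Define global and regular test functions as before. Put
\begin{gather*}
\Sigma f(g)=\sum_{s\in X_V(F)}f(g^{-1}\cdot s),\qquad f\in\cS(X_V(\A)),\\
J^V(\Psi)=\int_{[H]}\sum_{z\in V}\Sigma\Psi(h;h^{-1}z)\,dh .
\end{gather*}

\begin{proposition}\label{prop:geoU}
If $\Psi$ is regular, then $J^V(\Psi)$ converges absolutely and is continuous in $\Psi_\infty$. It equals $\sum_\xi\Orb(\xi;\Psi_\infty)\prod_{v<\infty}\Orb(\xi;\Psi_v)$, where $\xi$ runs over the regular $H(F)$-orbits.
\end{proposition}

\begin{proof}
Repeat the proof of Proposition \ref{prop:geoGL}, with $(x,y)$ replaced by $(z,z^*)$ and a basis of $V$ adapted to a minimal parabolic subgroup of $H$.
\end{proof}

\section{Fundamental lemma and smooth transfer}

\subsection{Matching of orbits}
We say that regular points $(s',x,y)\in X'\times W$ and $(s,z)\in X_V\times V$ \emph{match} if an $E$-linear isomorphism $E^n\to V$ takes $(s',x,y)$ to $(s,z,z^*)$. The definition makes sense over $F$ and over each $F_v$.

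We reduce to the Lie algebra setting of Jacquet and Rallis. Let $\mathfrak h_V$ be the space of self-adjoint operators on $V$. Define regularity and matching on $\mathfrak{gl}_n\times W$ and $\mathfrak h_V\times V$ by the same formulas as above. The orbital integrals are
\[
\eta\bigl(\det(x,Yx,\dots,Y^{n-1}x)\bigr)\int\Phi'(h^{-1}Yh,h^{-1}x,yh)\eta(h)\,dh,\qquad
\int\Phi^V(h^{-1}Yh,h^{-1}z)\,dh .
\]
A function $\Phi'$ and a family $(\Phi^V)_V$ are \emph{transfers} if these integrals agree at matching points.

\begin{theorem}\label{thm:JR}
\begin{enumerate}[\normalfont(1)]
\item Regular points have closed orbits and trivial stabilizers. Over $F$ and over each $F_v$, matching is a bijection between the regular orbits in $\mathfrak{gl}_n\times W$ and those in $\coprod_V\mathfrak h_V\times V$; see \cite[Lemma 3.1]{Zh}.
\item At a finite place, every Schwartz function $\Phi'$ and every family $(\Phi^V)$ has a transfer \cite{Zh}.
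\item At an archimedean place, the functions $\Phi'$ that have a Schwartz transfer are dense, and so are the families $(\Phi^V)$ that have one \cite{Xue}.
\item Let $v$ be good and inert in $E$. The characteristic function of the integral points of $\mathfrak{gl}_n\times W$ is a transfer of the following family: the characteristic function of the integral points for the $V$ that has a self-dual lattice, and $0$ for the other $V$ \cite{Yun,BPfl}.
\end{enumerate}
\end{theorem}

For $a\in M_v^\times$, put $\lambda=a/\bar a$ and
\[
\mathfrak c_a(Y)=\lambda(1+jY)(1-jY)^{-1}.
\]

\begin{lemma}\label{lem:cayley}
The map $\mathfrak c_a$ is an equivariant isomorphism from the open subset $\det(1-j^2Y^2)\ne0$ of $\mathfrak{gl}_n$ onto the open subset of $X'$ where $\det(s+\lambda)$ is invertible. The same holds for $\mathfrak h_V$ and $X_V$. These maps preserve regularity and matching. Put
\[
\epsilon_a(Y)=\eta\bigl((2a\bar a)^{n(n-1)/2}\det(1-j^2Y^2)^{n-1}\bigr).
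\]
Then $\Orb(\mathfrak c_a(Y),w;\Psi')$ is the Lie algebra orbital integral at $(Y,w)$ of the function
\[
(Y,w)\longmapsto\epsilon_a(Y)\,\Psi'(a(1+jY),w).
\]
\end{lemma}

\begin{proof}
The inverse map is given by $jY=(s-\lambda)(s+\lambda)^{-1}$. Both $\sigma$ and $c$ send $j$ to $-j$ and $\lambda$ to $\lambda^{-1}$. So $s\sigma(s)=1$ is equivalent to $\sigma(Y)=Y$, and $s$ is unitary if and only if $Y$ is self-adjoint. The elements $s$ and $Y$ generate the same algebra, so regularity and matching are preserved.

Put $g=a(1+jY)$, so that $s(g)=\mathfrak c_a(Y)$. We have
\[
s^ix=(1-jY)^{1-n}\,\lambda^i(1+jY)^i(1-jY)^{n-1-i}x .
\]
The polynomials $\lambda^i(1+jY)^i(1-jY)^{n-1-i}$ are obtained from $1,Y,\dots,Y^{n-1}$ by the $(n-1)$st symmetric power of a $2\times2$ matrix with determinant $2j\lambda$. Hence
\[
\det(x,\dots,s^{n-1}x)=(2j\lambda)^{n(n-1)/2}\det(1-jY)^{1-n}\det(x,\dots,Y^{n-1}x).
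\]
It follows that $\omega(g,w)=\epsilon_a(Y)\eta(\det(x,\dots,Y^{n-1}x))$. Finally, $h^{-1}g=a(1+jh^{-1}Yh)h^{-1}$, and the right factor $h^{-1}$ changes the character $\eta(h)^n$ into $\eta(h)$.
\end{proof}

The charts are defined by conditions on the characteristic polynomial of $s$. They cover $X'$ and $X_V$, since there are infinitely many $\lambda$. This is also true over $F$, with $a\in M^\times$. So, locally and globally, matching is a bijection between the regular orbits in $X'\times W$ and those in $\coprod_VX_V\times V$.

\subsection{Smooth transfer}
Suppose first that $v$ splits in $E$. Choose a place of $E$ above $v$ and a basis of the corresponding component of $V$, integral if $v$ is good. Projection to this component identifies $(G,H,X_V,V)$ with $(G',H',X',W)$ over $F_v$. Since $\eta_v=1$, corresponding functions have the same orbital integrals. At such a place, we say that two test functions are \emph{transfers} if they are equal under this identification.

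At any other place, we say that $\Psi'$ and $(\Psi^V)_V$ are \emph{transfers} if their orbital integrals agree at all matching regular points.

\begin{proposition}\label{prop:transfer}
\begin{enumerate}[\normalfont(1)]
\item At a finite place, every $\Psi'$ and every family $(\Psi^V)$ has a transfer.
\item At an archimedean place, those that have a transfer are dense on each side.
\item At any place, a test function or family with compact support in the regular locus has a transfer of the same kind, whose support meets only orbits that match points of the given support.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $v$ does not split in $E$. Compactly supported functions are dense. By a partition of unity on the space of characteristic polynomials, we may assume that the given function is supported in one chart.

Move it to the Lie algebra by Lemma \ref{lem:cayley}. Choose a smooth function $\beta$ of the characteristic polynomial that equals $1$ on the support and is compactly supported in the set of polynomials belonging to the chart. Apply Theorem \ref{thm:JR}(2), or approximate the function using Theorem \ref{thm:JR}(3). Then multiply both members of each resulting pair by $\beta$. The products are still transfers. They are Schwartz functions on the chart, so they extend by zero to the symmetric spaces. This proves (1) and (2).

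For (3), note that the regular loci on the two sides are principal bundles over the same manifold of orbits. Every compactly supported smooth function on that manifold is therefore an orbital integral on either side, of a compactly supported function lying over its support.
\end{proof}

\subsection{Fundamental lemma}

\begin{theorem}\label{thm:FL}
At a good place, the unramified test functions are transfers.
\end{theorem}

\begin{proof}
We may assume that $v$ is inert in $E$. Consider a pair of matching points. If the characteristic polynomial of $s$ is not integral, both orbital integrals vanish.

Otherwise $\det s$ is a unit. The norm one torus of $M/F$ has more than $n$ points over the residue field. So there is a unit $a$ such that $\det(s+\lambda)$ is a unit. Write $s=\mathfrak c_a(Y)$. Then
\[
1-jY=2\lambda(s+\lambda)^{-1}\qquad\text{and}\qquad 1+jY=2s(s+\lambda)^{-1}
\]
have unit determinants. Thus $\epsilon_a(Y)=1$, and a conjugate of $s$ is integral if and only if the corresponding conjugate of $Y$ is integral. On the general linear side, $a(1+jY)\in G'(\cO_v)$ whenever $Y$ is integral. By Lemma \ref{lem:cayley}, the two orbital integrals are those of Theorem \ref{thm:JR}(4).
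\end{proof}

\section{Comparison of relative trace formulas}

By \emph{matching data} we mean a pair of transfers $\Psi'_v$ and $(\Psi_v^{V_v})$ for each $v$. We require them to be unramified outside a finite set $S$ that contains the archimedean places and the places that are not good. We also require them to be regular at a totally split place $v_1\in S$. Taking products gives global test functions $\Psi'$ and $\Psi^V$, and $\Psi^V=0$ for all but finitely many $V$. Propositions \ref{prop:geoGL} and \ref{prop:geoU} give
\begin{equation}\label{eq:geom}
I(\Psi')=\sum_VJ^V(\Psi^V).
\end{equation}
This remains true for nonfactorizable archimedean components, provided that their orbital integrals over $F_\infty$ agree at matching points.

Throughout this section, $\Pi$ is a Hermitian cuspidal representation with $\Pi^{\sigma c}\cong\Pi$. By \cite{AC}, it is the base change of exactly two cuspidal representations of $G'(\A)$, namely $\Pi_M$ and $\Pi_M\otimes\eta_{L/M}$.

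\subsection{Spectral side of relative trace formulas}
Let $\cA'$ be the sum of those of these two representations whose central character is trivial on $\A^\times$. Let $\cA^V$ be the sum of the cuspidal representations of $G(\A)$ with base change $\Pi$. We write $\pr$ for the orthogonal projection onto either space. At each level these spaces have finite length, and their smooth vectors decay rapidly modulo the center. So $\pr\Sigma$ is a continuous equivariant map from $\cS(X'(\A))$ to $\cA'$, and from $\cS(X_V(\A))$ to $\cA^V$.

Define $I_\Pi$ and $J^V_\Pi$ by replacing $\Sigma$ with $\pr\Sigma$ in the definitions of $I$ and $J^V$. The integral $J_\Pi^V$ converges absolutely by rapid decay.

For $I_\Pi$, write $h=th_1$, where $t>0$ is central and $|\det h_1|=1$. For $\Phi\in\cS(W(\A))$ and every $A$, there is an $A'$ such that
\begin{equation}\label{eq:center}
\sum_{x\ne0,\ y\ne0}|\Phi(h^{-1}x,yh)|\ll\min(t,t^{-1})^A\,|h_1|^{A'}
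\end{equation}
for $h_1$ in a Siegel set. Indeed, for large $t$ the sum over $y$ decays rapidly in $t$, while the sum over $x$ grows by a fixed power. The roles are reversed for small $t$. A regular test function vanishes when $x=0$ or $y=0$. Hence $I_\Pi(\Psi')$ converges absolutely for regular $\Psi'$.

\subsection{Multipliers}
Let $T$ be the set of totally split places outside $S$. At places of $T$ we have identified $G$ with $G'$, and we let $\cH_T$ be their common spherical Hecke algebra. Both groups become $\Res_{L/E}\GL_n$ over $E$. After choosing a complex embedding of $E$ above each archimedean place, we can therefore identify the centers $\cZ$ of their enveloping algebras. The representation $\Pi$ defines a character $\chi$ of $\cZ\otimes\cH_T$. This algebra acts by $\chi$ on the vectors of $\cA'$ and $\cA^V$ that are unramified at $T$.

Let $\mathbf G$ be $G'$ or $G$. In \cite[Section 2]{BPLZZ} there is constructed an algebra $\cM(\mathbf G_\infty)$ of entire functions of the infinitesimal character, which contains $\cZ$. Each $\mu$ in this algebra defines a continuous operator $\mu\star$ on $\cS(\mathbf G_\infty)$. This operator commutes with left and right translations, and
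\[
\pi(\mu\star f)=\mu(\pi)\pi(f)
\]
for every irreducible admissible $\pi$. It acts on any smooth representation of moderate growth, and in particular on our test functions, by $\mu\star(f*u)=(\mu\star f)*u$. A \emph{multiplier} is an element of $\cM(\mathbf G_\infty)\otimes\cH_T$.

\begin{theorem}[{\cite[Theorem 3.6]{BPLZZ}}]\label{thm:isolation}
Fix a compact open subgroup that is hyperspecial at $T$. Suppose that no representation induced from a cuspidal representation of a proper Levi subgroup has the Hecke eigenvalues $\chi$ at almost all places of $T$. Then there is a multiplier $\mu$ with $\mu(\chi)=1$ and the following property. For every Schwartz function $f$ of the given level, $R(\mu\star f)$ maps the $L^2$-space of $[\mathbf G]$ modulo the split center into the space of cusp forms of type $\chi$.
\end{theorem}

The hypothesis holds here. Otherwise, base change would produce a noncuspidal isobaric representation that agrees with $\Pi$ at almost all places of degree one, contrary to (b) in Section \ref{sec:notation}. For the same reason, the cusp forms of type $\chi$ lie in $\cA'$ or $\cA^V$.

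Thus $R(\mu\star f)=R(f)\pr$. By continuity, this identity extends from $L^2$ to functions of moderate growth. Every element of $\cS(X'(\A))$ or $\cS(X_V(\A))$ is a finite sum of convolutions $f*u$. Hence, for regular test functions of the given level,
\begin{equation}\label{eq:isolate}
I(\mu\star\Psi')=I_\Pi(\Psi')\qquad\text{or}\qquad J^V(\mu\star\Psi)=J^V_\Pi(\Psi),
\end{equation}
according as $\mathbf G=G'$ or $G$. We call such a $\mu$ \emph{isolating}.

We next compare multipliers on the two sides, and this is where \eqref{eq:H} is used. Let $v$ be a real place that ramifies in $E$. Then $v$ splits in $K$, and
\[
G'(F_v)=\GL_n(\C),\qquad G(F_v)=\U(V_v)\times\U(V_v),\qquad X_V(F_v)\cong\U(V_v),
\]
the last by projection to the first factor. Infinitesimal characters on either side are pairs $(\lambda_1,\lambda_2)$, and $\chi$ has the form $(\lambda,-\lambda)$ at $v$.

Given a multiplier $\mu'$ for $G'$, substitute $(\lambda,-\lambda)$ at each such place and leave the other variables alone. This restriction along the base change map gives a multiplier $\mu$ for the group in which $G'(F_v)$ is replaced by $\U(V_v)$, as in \cite[Section 4]{BPLZZ}. We let $\mu$ act through the first factor of $G(F_v)$, and we call it the \emph{pullback} of $\mu'$. We have $\mu(\chi)=\mu'(\chi)$. An element of $\cZ$ acts on $\cS(X_V)$ in the same way as its pullback.

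\begin{lemma}\label{lem:compatible}
For matching data, $\mu'\star\Psi'$ and $(\mu\star\Psi^V)$ have equal orbital integrals at matching regular points. In particular, they satisfy \eqref{eq:geom}.
\end{lemma}

\begin{proof}
The assertion for $\cH_T$ is clear, so we consider only archimedean multipliers. Let $v$ be a real place that ramifies in $E$. By continuity, it suffices to treat the orbits with $yx=\langle z,z\rangle=t$, for a fixed $t\in\R^\times$.

The quadric $\langle z,z\rangle=t$, if nonempty, is the orbit of a vector $z_t$ with stabilizer $H_t=\U(z_t^\perp)$. Choose a Schwartz function $\Xi$ such that $\Psi^V(s,h^{-1}z_t)=\int_{H_t}\Xi(s,uh)\,du$, and put
\[
f^V(s)=\int_H\Xi(h^{-1}sh,h)\,dh .
\]
Then $\Orb(s,z_t;\Psi^V)=\int_{H_t}f^V(u^{-1}su)\,du$. The same construction, with the character $\eta^n$, takes $\Psi'$ to a function $f'\in\cS(X'_v)$ and replaces $H'$ by $\GL_{n-1}(\R)$. Both constructions commute with multipliers, because multipliers commute with translations.

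Now scale the Hermitian forms by $t^{-1}$. The new orbital integrals are the Jacquet--Rallis integrals for $\U_{n-1}\times\U_n$, after the usual contraction of the first factor. Our factor $\omega$ agrees with the transfer factor of \cite[Section 2]{Zh} up to a nonzero constant depending only on $V$ and $t$. Matching of these integrals has a spectral characterization \cite[Lemma 4.9]{BPLZZ}, which rests on \cite{BPpl}. Namely, there are constants $\kappa_V\neq0$ such that $f'$ and $(f^V)$ are transfers if and only if
\begin{equation}\label{eq:spectralchar}
I_{\BC(\tau_0)\boxtimes\BC(\tau)}(f')=\kappa_V\,J_{\tau_0\boxtimes\tau}(f^V)
\end{equation}
for all $V$ and all distinguished tempered representations $\tau_0\boxtimes\tau$ of $H_t\times\U(V)$. Here $I$ and $J$ denote the local Jacquet--Rallis relative characters.

Apply these relative characters at all the real places that ramify in $E$. At the other archimedean places, lift the common test function to the group and apply an arbitrary irreducible representation. The results on the two sides are equal. The operators $\mu'\star$ and $\mu\star$ multiply them by the same scalar, by the definition of the pullback, so they remain equal. Irreducible representations separate Schwartz functions. We may therefore apply the converse implication in \eqref{eq:spectralchar}, at one place after another, to obtain the equality of orbital integrals.
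\end{proof}

The pullback of an isolating multiplier need not be isolating. The next lemma gets around this.

\begin{lemma}\label{lem:eigen}
Let $\nu\in\cM(G_\infty)$ satisfy $\nu(\chi)=1$. There is a $k\ge 1$ with the following property. If $D$ is a continuous functional on a smooth representation of $G_\infty$ of moderate growth, and $\cZ$ acts on $D$ by $\chi$, then $D\circ(1-\nu)^k=0$.
\end{lemma}

\begin{proof}
Let $Q$ be the quotient of $\cS(G_\infty)$ by the closure of the ideal generated by $\ker(\chi|_{\cZ})$. By Harish-Chandra, the $\cZ$-eigenfunctions on $G_\infty$ with given left and right types under a maximal compact subgroup form a finite-dimensional space. So $Q$ is an admissible representation of $G_\infty\times G_\infty$ with an infinitesimal character. It therefore has finite length, say at most $k$.

The operator $\nu\star$ preserves closed subrepresentations and acts by $\nu(\chi)=1$ on each irreducible subquotient. Hence $(1-\nu)^k$ annihilates $Q$. For every vector $u$, the functional $f\mapsto D(f*u)$ factors through $Q$, and the vectors $f*u$ span the representation.
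\end{proof}

\subsection{Relative trace identity}

\begin{proposition}\label{prop:identity}
For matching data we have
\[
I_\Pi(\Psi')=\sum_VJ^V_\Pi(\Psi^V).
\]
\end{proposition}

\begin{proof}
Fix levels for $\Psi'$ and for the finitely many $V$ that occur. Let $\mu'$ be isolating for $G'$, and let $\mu$ be its pullback. By \eqref{eq:isolate} and Lemma \ref{lem:compatible},
\begin{equation}\label{eq:half}
I_\Pi(\Psi')=\sum_VJ^V(\mu\star\Psi^V).
\end{equation}
Keep the components outside $T\cup\infty$ fixed. Group the terms on the right according to the isometry class $V_\infty$, and write $D_{V_\infty}$ for the sum over one group. It is a functional of the components at $T\cup\infty$, continuous in the archimedean one.

Equation \eqref{eq:half} remains valid if we replace the archimedean components by any other transfers and then apply any $z\in\cZ\otimes\cH_T$ on both sides. Applying $z$ multiplies the left side by $\chi(z)$. By Proposition \ref{prop:transfer}(2), the families that have transfers are dense in the direct sum over $V_\infty$. Hence each $D_{V_\infty}$ is an eigenfunctional of $\cZ\otimes\cH_T$ with character $\chi$.

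Fix $V_\infty$, and let $\nu$ be a product of isolating multipliers, one for each $V$ in the corresponding group. On $D_{V_\infty}$, the multiplier $\nu$ acts as an archimedean multiplier with value $1$ at $\chi$. By Lemma \ref{lem:eigen}, $D_{V_\infty}$ is unchanged by $\nu_k=1-(1-\nu)^k$ for some $k$. The multiplier $\nu_k$ is divisible by $\nu$ and has value $1$ at $\chi$, so it is isolating for each of these $V$. Summing over the group, we obtain
\[
\sum J^V(\mu\star\Psi^V)=\sum J^V(\nu_k\star\mu\star\Psi^V)=\sum J_\Pi^V(\mu\star\Psi^V)=\sum J^V_\Pi(\Psi^V).\qedhere
\]
\end{proof}

\section{Local distributions}

We keep the assumptions on $\Pi$ from the previous section.

\subsection{Periods on the general linear group}\label{sec:flicker}
We recall Flicker's theory \cite{Fl88,FZ}; see \cite{BPas} for the archimedean places. The function $L(s,\Pi_M,\As_{M/F}\otimes\eta^{n-1})$ has a pole at $s=1$ if and only if the central character of $\Pi_M$ is trivial on $\A^\times$ and the period
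\[
\varphi\longmapsto\int_{\A^\times H'(F)\bs H'(\A)}\varphi(h)\eta(h)^{n-1}\,dh
\]
is nonzero on $\Pi_M$. By unfolding, this happens exactly when $\Pi_M\subseteq\cA'$ and the $\Pi_M$-component of $\pr\Sigma$ is nonzero.

Let $N$ be the group of upper unitriangular matrices. We take Whittaker models for a generic character of $N(\A_M)$ that is trivial on $N(\A)$. For a Whittaker function $\mathsf W$ of $\Pi_{M,v}$ and $\phi\in\cS(F_{v,n})$, put
\[
Z_v(s,\mathsf W,\phi)=\int_{N(F_v)\bs H'(F_v)}\mathsf W(h)\,\phi(e_nh)\,\eta(h)^n|\det h|^s\,dh ,
\]
where $e_n=(0,\dots,0,1)$. Since $\Pi_{M,v}$ is unitary and generic, this integral converges absolutely for $\operatorname{Re}s\ge1$. At $s=1$ it defines a nonzero continuous bilinear form. For factorizable $\varphi\in\Pi_M$ and $\phi$ that are unramified and normalized outside $S$, we have
\begin{multline}\label{eq:flicker}
\int_{[H']}\varphi(h)\sum_{y\ne0}\phi(yh)\,\eta(h)^n|\det h|^s\,dh\\
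=c_0\,L^S(s,\Pi_M,\As_{M/F}\otimes\eta^n)\prod_{v\in S}Z_v(s,\mathsf W_v,\phi_v),
\end{multline}
with a constant $c_0\ne0$. If $\phi$ and its Fourier transform vanish at $0$, the integral on the left converges for all $s$.

\begin{lemma}\label{lem:poles}
Let $\xi$ run over the four characters of $\Gal(L/F)$. Exactly one of the functions $L(s,\Pi_M,\As_{M/F}\otimes\xi)$ has a pole at $s=1$, and the others are holomorphic and nonzero there. For this $\xi$ we have $\xi\in\{\eta^{n-1},\eta^{n-1}\eta_{K/F}\}$. Moreover, $L(s,\Pi,\As_{L/E})$ has a pole at $s=1$ if and only if $\xi=\eta^{n-1}$.
\end{lemma}

\begin{proof}
The product of the four functions is $L(s,\Pi\times\Pi^\sigma)$. It has a simple pole at $s=1$, because $\Pi^\sigma\cong\Pi^c\cong\Pi^\vee$. None of the four vanishes at $s=1$, by \cite[Theorem 5.1]{Sh}. This proves the first assertion.

The restrictions of $\As_{M/F}$ to $K$ and to $E$ are $\As_{L/K}$ and $\As_{L/E}$. Thus $L(s,\Pi,\As_{L/K}\otimes\eta_{L/K}^{n-1})$ is the product of the factors for $\eta^{n-1}$ and $\eta^{n-1}\eta_{K/F}$, and it has a pole because $\Pi$ is Hermitian. Similarly, $L(s,\Pi,\As_{L/E})$ is the product of the factors for $1$ and $\eta$. The only character in both pairs is $\eta^{n-1}$.
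\end{proof}

\subsection{Passage to the limit}
For a test function $\Psi$ on the unitary side, put $\overline\Psi(s)=\int\Psi(s,z)\,dz$. For $f\in\cS(X_V(\A))$, put
\[
B^V(f)=\cP_V(\pr\Sigma f).
\]
On the general linear side, put $\Psi'^\flat(g,y)=\int\Psi'(g,x,y)\,dx$.

Take matching data, and choose a totally split place $v_3\notin S$, with prime ideal $\mathfrak p$ and residue field of size $q$. For $k\ge0$, replace the function $1_{W(\cO_{v_3})}$ on both sides by
\[
q^{-2nk}\,1_{\mathfrak p^{-k}W(\cO_{v_3})},
\]
whose Fourier transform is $1_{\mathfrak p^kW(\cO_{v_3})}$. We obtain matching data $\Psi'_k$ and $(\Psi_k^V)$.

\begin{proposition}\label{prop:limit}
\begin{enumerate}[\normalfont(1)]
\item We have $J^V_\Pi(\Psi_k^V)\to B^V(\overline{\Psi^V})$ as $k\to\infty$.
\item Suppose that $\int\Psi'_{v_2}(g,x,y)\,dy=0$ for all $(g,x)$, at some finite place $v_2\in S$. Then
\[
I_\Pi(\Psi'_k)\longrightarrow\int_{[H']}\sum_{y\ne0}(\pr\Sigma\Psi'^\flat)(h;yh)\,\eta(h)^n|\det h|\,dh .
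\]
\end{enumerate}
\end{proposition}

\begin{proof}
The bounds below are uniform in $k$ and continuous in the archimedean component. We may therefore assume that the test function has the form $f\otimes\Phi$. Put $\varphi=\pr\Sigma f$.

(1) Poisson summation gives $\sum_z\Phi_k(h^{-1}z)=\sum_z\widehat\Phi_k(h^{-1}z)$. We have $|\widehat\Phi_k|\le|\widehat\Phi_0|$, and each term with $z\neq0$ vanishes for large $k$. The sum therefore tends to $\widehat\Phi(0)=\int\Phi$, and it has moderate growth uniformly in $k$. Since $\varphi$ decays rapidly, dominated convergence applies.

(2) Put $\widehat\Phi(x',y')=\iint\Phi(x,y)\psi(yx'+y'x)\,dx\,dy$. By Poisson summation,
\[
I_\Pi(\Psi'_k)=\int_{[H']}\varphi(h)\,\eta(h)^n\sum_{x',y'}\widehat\Phi_k(h^{-1}x',y'h)\,dh .
\]
The terms with $x'=0$ vanish, by the assumption at $v_2$. The terms with $x'\ne0$ and $y'\ne0$ contribute an amount that tends to $0$, by \eqref{eq:center} and dominated convergence.

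There remain the terms with $y'=0$. Their integral does not depend on $k$. To see this, translate $h$ by a power of a central uniformizer at $v_3$, which changes neither $\varphi$ nor $\eta$. For $k=0$, the function $\widehat\Phi(\cdot,0)$ is the Fourier transform of $\Phi^\flat(y)=\int\Phi(x,y)\,dx$. A second Poisson summation gives
\[
\sum_{x'}\widehat\Phi(h^{-1}x',0)=|\det h|\sum_y\Phi^\flat(yh).
\]
Finally, $\Phi^\flat(0)=0$ by regularity at $v_1$.
\end{proof}

In case (2), the Fourier transform of $\Phi^\flat$ also vanishes at $0$. So the limit is the value at $s=1$ of the integral in \eqref{eq:flicker}.

\subsection{Nonvanishing results}
The first lemma will supply the regular component at $v_1$.

\begin{lemma}\label{lem:regular}
Let $v$ be a totally split finite place, so that $X'(F_v)\cong\GL_n(F_v)$. Let $\Theta$ be the character of an irreducible representation of $\GL_n(F_v)$. There is a test function $f\otimes\Phi$, supported on regular points, such that $\Theta(f)\int\Phi\ne0$.
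\end{lemma}

\begin{proof}
By Harish-Chandra, $\Theta$ is locally constant and nonzero near some regular semisimple element $s_0$. Choose $w_0$ such that $(s_0,w_0)$ is regular. Take for $f$ and $\Phi$ the characteristic functions of small neighborhoods of $s_0$ and $w_0$.
\end{proof}

For the rest of this section, assume that $\Pi_M$ satisfies condition (3) of Theorem \ref{thm:main}. Then the $\Pi_M$-component of $\pr\Sigma$ is nonzero. By local multiplicity one \cite{Fl91,AG}, it is a tensor product of nonzero equivariant maps $p_v$ from $\cS(X'_v)$ to the Whittaker models of the $\Pi_{M,v}$. For almost all $v$, the function $p_v(f^\circ)$ is the normalized spherical Whittaker function.

\begin{definition}
Let $I_v$ be the continuous functional on $\cS(X'_v\times W_v)$ such that
\[
I_v(f\otimes\Phi)=Z_v(1,p_vf,\Phi^\flat).
\]
\end{definition}

The functional $I_v$ is nonzero, and $I_v(\Psi')$ depends only on $\Psi'^\flat$.

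\begin{lemma}\label{lem:v1}
If $v$ is finite and totally split, then $I_v$ is nonzero on a test function that is supported on regular points.
\end{lemma}

\begin{proof}
We have $\Pi_{M,v}=\tau\boxtimes\tau^\vee$. Integration over the mirabolic subgroup of $H'(F_v)$ defines an $H'(F_v)$-invariant functional $\ell$ on this representation, by Bernstein's theorem \cite{Be}. Hence $Z_v(1,\mathsf W,\phi)=\ell(\mathsf W)\int\phi$, for a suitable normalization of $\ell$. The distribution $\ell\circ p_v$ is a nonzero multiple of an irreducible character of $\GL_n(F_v)$. Now apply Lemma \ref{lem:regular}.
\end{proof}

\begin{lemma}\label{lem:v2}
There are a place $v_2$, inert in both $E$ and $K$, and a test function $\Psi'_{v_2}$ with the following properties.
\begin{enumerate}[\normalfont(1)]
\item $I_{v_2}(\Psi'_{v_2})\ne0$.
\item $\int\Psi'_{v_2}(g,x,y)\,dy=0$ for all $(g,x)$.
\item For every global test function $\Psi'$ with this component, the $(\Pi_M\otimes\eta_{L/M})$-component of $\pr\Sigma\Psi'$ vanishes.
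\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Pi$ is cuspidal, $\Pi_M\not\cong\Pi_M\otimes\eta_{L/M}$. By strong multiplicity one, the two representations differ above some good place $v=v_2$. Such a place is split in $M$ and inert in $E$ and $K$, since otherwise $\eta_{L/M}$ is trivial above it. Thus
\[
\Pi_{M,v}=\tau\boxtimes(\tau^\vee\otimes\eta^{n-1}),\qquad\tau\not\cong\tau\otimes\eta .
\]
In particular, $\Pi_{M,v}$ has no nonzero $(H'(F_v),\eta^n)$-equivariant functional.

Suppose that $Z_v(1,\mathsf W,\phi)=0$ whenever $\int\phi=0$. Then $Z_v(1,\mathsf W,\phi)=\ell(\mathsf W)\int\phi$, and $\ell$ is a nonzero $(H'(F_v),\eta^n)$-equivariant functional. This is impossible. So there are $\mathsf W$ and $\phi$ with $\int\phi=0$ and $Z_v(1,\mathsf W,\phi)\ne0$.

The representations $\Pi_{M,v}$ and $\Pi_{M,v}\otimes\eta_{L/M}$ are nonisomorphic irreducible quotients of $\cS(X'_v)$, each occurring once. So there is an $f\in\cS(X'_v)$ with $p_vf=\mathsf W$ and with image zero in the second quotient. Take $\Psi'_{v_2}(g,x,y)=f(g)\phi'(x)\phi(y)$, where $\int\phi'=1$.
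\end{proof}

\begin{proposition}\label{prop:formula}
Let $S$ be sufficiently large, with $v_1,v_2\in S$. There is a constant $C\ne0$ such that
\begin{equation}\label{eq:formula}
\sum_VB^V(\overline{\Psi^V})=C\prod_{v\in S}I_v(\Psi'_v)
\end{equation}
for all matching data that are unramified outside $S$ and whose component at $v_2$ is given by Lemma \ref{lem:v2}.
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:identity} to $\Psi'_k$ and $(\Psi^V_k)$, and let $k\to\infty$ using Proposition \ref{prop:limit}. Only $\Pi_M$ contributes on the general linear side, by Lemma \ref{lem:v2}(3). Evaluate its contribution by \eqref{eq:flicker} at $s=1$. The constant $C$ is a nonzero multiple of $L^S(1,\Pi_M,\As_{M/F}\otimes\eta^n)$, which is finite and nonzero by Lemma \ref{lem:poles}.
\end{proof}

\section{Proof of main results}

\subsection{Proof of Theorem \ref{thm:main}}
\emph{Equivalence of {\normalfont(2)} and {\normalfont(3)}.} If (2) holds, then $\Pi^\sigma\cong\Pi^\vee\cong\Pi^c$. So either condition implies that $\Pi^{\sigma c}\cong\Pi$, and Lemma \ref{lem:poles} gives the equivalence.

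\emph{Proof that {\normalfont(3)} implies {\normalfont(1)}.} Choose $\Psi'_{v_1}$ and $\Psi'_{v_2}$ by Lemmas \ref{lem:v1} and \ref{lem:v2}. At every other place of $S$, choose $\Psi'_v$ with $I_v(\Psi'_v)\ne0$. By Proposition \ref{prop:transfer} and the continuity of $I_v$, we can arrange that each $\Psi'_v$ has a transfer. With Theorem \ref{thm:FL}, this gives matching data for which the right side of \eqref{eq:formula} is nonzero. Hence $B^V\ne0$ for some $V$. Then $\cP_V$ is nonzero on $\cA^V$, and so on one of its irreducible summands.

\emph{Proof that {\normalfont(1)} implies {\normalfont(3)}.} Suppose that $\cP_V$ is nonzero on $\pi$. At a totally split place, $\pi_v=\tau_1\boxtimes\tau_2$ has a nonzero $H(F_v)$-invariant functional, so $\tau_2\cong\tau_1^\vee$. By (b) in Section \ref{sec:notation}, we get $\Pi^\sigma\cong\Pi^\vee$. Thus $\Pi^{\sigma c}\cong\Pi$, and Proposition \ref{prop:identity} applies to $\Pi$.

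We show that $B^V\ne0$. Let $\tilde f\in C_c^\infty(G(\A))$. Define $f$ on the open orbit $G(\A)\cdot1$ by $f(g\cdot1)=\int_{H(\A)}\tilde f(gh)\,dh$, and extend it by zero. By \eqref{eq:hasse},
\[
\Sigma f(g)=\int_{[H]}\sum_{\gamma\in G(F)}\tilde f(g^{-1}\gamma h)\,dh .
\]
For $\tilde f=f_0*f_0^*$, it follows that
\[
B^V(f)=\sum_\varphi|\cP_V(R(f_0)\varphi)|^2,
\]
where $\varphi$ runs over an orthonormal basis of $\cA^V$. This is positive for a suitable $f_0$. By continuity, $B^V$ is nonzero on some factorizable function $f$.

Let $v_1$ be a totally split finite place. All summands of $\cA^V$ have the same component at $v_1$, and $B^V$ is invariant under $H(F_{v_1})$. So, as a function of $f_{v_1}$, the number $B^V(f)$ is a nonzero multiple of an irreducible character of $\GL_n(F_{v_1})$. By Lemma \ref{lem:regular}, we obtain a regular factorizable test function $\Psi^V$ with $B^V(\overline{\Psi^V})\ne0$.

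At each place, extend $\Psi^V_v$ by zero to a family indexed by all local Hermitian spaces. At the finite places, these families have transfers. At the archimedean places, approximate them by families that have transfers. By continuity, we obtain matching data with $\sum_{V'}B^{V'}(\overline{\Psi^{V'}})\ne0$. Propositions \ref{prop:limit}(1) and \ref{prop:identity} now give $I_\Pi(\Psi'_k)\ne0$ for large $k$. Hence $\pr\Sigma$ is nonzero on $\cS(X'(\A))$. By Section \ref{sec:flicker}, one of the two descents of $\Pi$ to $M$ satisfies (3). \qed

\subsection{Proof of Theorem \ref{thm:signature}}
Start with matching data for which both sides of \eqref{eq:formula} are nonzero. Let $v\in S$ be split in $K$ and nonsplit in $E$, so that $v\neq v_1,v_2$. We will change $\Psi'_v$ so that $I_v(\Psi'_v)$ stays nonzero and the transfer is supported on a single Hermitian space of the required kind.

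Fix the components away from $v$. Then \eqref{eq:formula} takes the form
\begin{equation}\label{eq:local}
I_v(\Psi'_v)=\sum_{V_v}b^{V_v}\bigl(\overline{\Psi_v^{V_v}}\bigr)
\end{equation}
for all transfers at $v$. Here $b^{V_v}$ is a conjugation-invariant distribution on $X_{V_v}\cong\U(V_v)$. It factors through finitely many representations $\tau\boxtimes\tau^\vee$, by (a) in Section \ref{sec:notation}. So it is a finite linear combination of irreducible characters, and these belong to discrete series if $v\in R$.

Some $b^{V_v}$ is nonzero. It is then given by a nonzero continuous function near some regular semisimple element $s_0$. If $v\in R$, we can take $s_0$ elliptic, because discrete series characters are linearly independent on the elliptic set. Take a small bump function around a regular point $(s_0,z_0)$, and transfer it by Proposition \ref{prop:transfer}(3). By \eqref{eq:local}, $I_v$ is nonzero on the transfer.

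Recall that $I_v(\Psi')=I_v^\flat(\Psi'^\flat)$ for a distribution $I_v^\flat$ on $X'\times F_n$. We have shown that the support of $I_v^\flat$ contains a point $(s_1,y_1)$ such that $y_1$ is cyclic for $s_1$ and the characteristic polynomial of $s_1$ is close to that of $s_0$. Write $s_1=\mathfrak c_a(Y_1)$. We choose $x_1\in F_v^n$ as follows.
\begin{itemize}
\item If $v\in R$, then $Y_1$ has distinct real eigenvalues. In an eigenbasis, no coordinate $y_{1,i}$ vanishes. A regular point $(Y_1,x,y_1)$ matches a point for the Hermitian form $\diag(x_iy_{1,i})$. Choose $x_1$ so that this form has signature $(p_v,q_v)$.
\item If $v\notin R$, choose $x_1$ so that $y_1Y_1^kx_1=0$ for $0\le k<n-1$ and $y_1Y_1^{n-1}x_1=1$. The matching Hermitian space has the antitriangular Gram matrix $(y_1Y_1^{i+k}x_1)$. Its unitary group is therefore quasi-split.
\end{itemize}
Take $\beta$ supported near $(s_1,y_1)$ with $I_v^\flat(\beta)\ne0$, and take $\phi$ supported near $x_1$ with $\int\phi=1$. Put
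\[
\Psi'_v(g,x,y)=\beta(g,y)\phi(x).
\]
Then $I_v(\Psi'_v)\ne0$. If the supports are small enough, every point in the support of $\Psi'_v$ is regular and matches a point for the same Hermitian space as $(s_1,x_1,y_1)$. By Proposition \ref{prop:transfer}(3), $\Psi'_v$ has a transfer that vanishes for all other spaces.

Make this change at each such $v\in S$ in turn. The right side of \eqref{eq:formula} is still nonzero, so some $V$ contributes to the left side. This $V$ is as required at the places we have changed. At places that split in $E$ the group $\U(V)$ is split, and outside $S$ it is unramified. \qed

\subsection{Proof of Corollary \ref{cor:cycles}}
The integral over $\Sh_V$ of a class in the $\Pi$-part is a Galois period of an element of $\cA^V$. If it is nonzero, Theorem \ref{thm:main} gives the pole.

Conversely, suppose that there is a pole. Take $V$ and $\pi$ as in Theorem \ref{thm:signature}, with $R$ the set of all real places. At a finite place that does not split in $K$, every element of $F_v^\times$ is a norm from $L_v$ to $K_v$. Hence $\U(V_K)$ is quasi-split at all finite places.

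Since $\cP_V$ is nonzero on $\pi$, we have $\pi_\infty=\tau\boxtimes\tau^\vee$, where $\tau$ is a discrete series representation of $H(F_\infty)$ with trivial infinitesimal character. Moreover, $\cP_V$ is the product of the canonical pairing on $\tau\boxtimes\tau^\vee$ and a nonzero functional $\cP_f$ on $\pi_f$. Choose $\varphi_f$ with $\cP_f(\varphi_f)\ne0$, and choose a neat level that fixes $\varphi_f$.

Let $K_\infty$ be a maximal compact subgroup of $H(F_\infty)$, and let $\mathfrak h=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition of its Lie algebra. By \cite[Chapter II]{BW}, there is a nonzero
\[
\alpha\in\Hom_{K_\infty}(\wedge^m\mathfrak p,\tau)=H^m(\mathfrak h,K_\infty;\tau).
\]
Its conjugate Hodge dual $*\bar\alpha$ is a cocycle of degree $m$ with values in $\tau^\vee$. Thus $(\alpha\boxtimes*\bar\alpha)\otimes\varphi_f$ defines a class in the $\Pi$-part of $H^{2m}(\Sh_{V_K},\C)$. Its integral over $\Sh_V$ is a nonzero multiple of $\|\alpha\|^2\,\cP_f(\varphi_f)$, which is nonzero. \qed

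\end{document}
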